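\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\msd}{\mathsf m}
\allowdisplaybreaks

\begin{document}

\title{Diffusivity of random walk on\\critical planar dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For the random walk on critical dynamical site percolation on the triangular lattice, we determine the mean squared displacement up to constant factors, uniformly in time and in the refresh rate $\mu$. The answer is given in terms of the resistance, volume and number of pivotal sites of static critical clusters. As a corollary, the diffusion constant is $\mu^{48\beta/(48\beta+127)+o(1)}$ as $\mu\to0$, where $\beta$ is the resistance exponent of critical percolation. This improves on the known upper bound of $\mu^{5/132+o(1)}$, and supplies a matching lower bound.
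\end{abstract}

\section{Introduction}

Transport through a medium whose connections are slowly rearranged has long been studied in physical chemistry \cite{DNR}. A basic mathematical model is the \emph{random walk on dynamical percolation} of Peres, Stauffer and Steif \cite{PSS}, in which the edges or sites of a lattice are resampled at rate $\mu$ while a particle moves on the open ones. The large-scale motion is diffusive for each $\mu>0$, and one would like to know how the diffusion constant behaves as $\mu\to0$. For subcritical bond percolation on $\Z^d$ it is at most of order $\mu$ \cite{PSS}, whereas in the supercritical case it stays bounded away from zero \cite{GJPSWY}. At criticality, Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJPSWY} obtained the upper bound $\mu^{5/132+o(1)}$ on the triangular lattice, but the true order remained open. The purpose of this article is to identify it.

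We begin with the model. The triangular lattice is taken to be $\Z^2$, with the neighbours of the origin being $\pm e$ for $e\in B:=\{e_1,e_2,e_2-e_1\}$. At time zero the sites are open independently with probability $1/2$, and each site is then resampled from the same law at rate $\mu$. The walk $(X_t)_{t\geq0}$ starts at the origin, and jumps at rate one along each edge whose two endpoints are currently open. We write $\msd_\mu(t)$ for the expected squared Euclidean length of $X_t$ in the usual equilateral embedding, averaged over both walk and environment.

Our results involve only static critical quantities. Let $\La_n:=[-n,n]^2\cap\Z^2$, and let $\pi_1(n)$ and $\pi_4(n)$ be the one-arm and alternating four-arm probabilities (see Section \ref{armsec}). Let $r(n)$ be the expected effective resistance between the left and right sides of $\La_n$, given that they are connected. We set
\[v(n):=n^2\pi_1(n),\qquad \theta(n):=n^2\pi_4(n),\qquad \tau(n):=r(n)v(n).\]
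These are the orders of the volume of a large cluster in $\La_n$, of the number of pivotal sites, and of the commute time across the cluster. It is known from \cite{LSW,SW} that $v(n)=n^{91/48+o(1)}$ and $\theta(n)=n^{3/4+o(1)}$. Moreover, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently proved that $r(n)=n^{\beta+o(1)}$ for some $\beta\in[3/4,4/3]$. In the following, $\asymp$ means equality up to absolute constant factors.

\begin{thm}\label{main}
For $\mu\in[0,1]$ and $t\geq1$, let $\ell(t,\mu)$ be the smallest $n\in\{1,2,4,\dots\}$ such that $\tau(n)\max\{t^{-1},\mu\theta(n)\}\geq1$. Then
\[\msd_\mu(t)\asymp\frac{t}{r(\ell(t,\mu))}.\]
\end{thm}

Letting $t\to\infty$ gives the diffusion constant. Write $\ell_\mu$ for the smallest $n\in\{1,2,4,\dots\}$ such that $\mu\tau(n)\theta(n)\geq1$.

\begin{cor}\label{maincor}
(a) For $\mu\in(0,1]$, the limit $D(\mu):=\lim_{t\to\infty}\msd_\mu(t)/t$ satisfies $D(\mu)\asymp1/r(\ell_\mu)$. In particular, as $\mu\to0$,
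\[D(\mu)=\mu^{\gamma+o(1)},\qquad\text{where}\quad\gamma=\frac{48\beta}{48\beta+127}\in\left[\frac{36}{163},\frac{64}{191}\right].\]
(b) Let $t_\mu:=\tau(\ell_\mu)=\mu^{-(48\beta+91)/(48\beta+127)+o(1)}$. If $t\geq \max\{t_\mu,1\}$, then $\msd_\mu(t)\asymp D(\mu)t$. If $t\leq t_\mu$, then $\msd_\mu(t)=t^{91/(48\beta+91)+o(1)}$ as $t\to\infty$, uniformly in $\mu$.
\end{cor}

Thus $\gamma>0.22$, to be compared with $5/132<0.04$. The value of $\beta$ is not known, but simulations give $\beta\approx0.98$ \cite{Gra}, and so $\gamma\approx0.27$. Heuristically, a cluster of diameter $n$ is explored in time $\tau(n)$, and has a pivotal site resampled after time $1/(\mu\theta(n))$. These times balance at $n=\ell_\mu$. The walk spends a fraction $\pi_1(n)$ of its time in such clusters, which suggests that $D(\mu)\approx\pi_1(n)n^2/\tau(n)=1/r(n)$. Note that diffusive behaviour sets in long before the time $1/\mu$ at which a typical site is first resampled. Before that, the exponent in part (b) is the one predicted for the static model in \cite{GAA}. (For recent work on the static diffusivity near criticality in high dimensions, see \cite{GHL}.)

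Our approach has a parallel in the work of Croydon, Hambly and Kumagai \cite{CHK}, see also \cite{Cro}. There, a strongly recurrent process is controlled through two separate inputs: a resistance metric, which determines its trajectory, and a measure, which determines its clock. Both are read off from a finite network that approximates the space. In our setting the space changes as the walk moves, so the convergence theorems of those articles do not apply. However, the same separation is visible in the variational formula for $\msd_\mu(t)$, where moves of the walk are controlled by resistance and moves of the environment by volume. For the lower bound, we reduce to a finite network whose vertices are the large clusters in a box, and whose edges are resampled pivotal sites. For the upper bound, we follow \cite{GJPSWY} in comparing the dynamics with a slightly supercritical static configuration. The new step is to show that resistances in this configuration are of the critical order, which we do by adjusting a test function each time a site is opened.

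The background results are collected in Section \ref{prelimsec}. All but one are from the published literature; the exception is Theorem \ref{dmmy}, which is taken from the preprint \cite{DMMY}. Near-critical resistances are studied in Section \ref{ncsec}, and Theorem \ref{main} and Corollary \ref{maincor} are proved in Section \ref{msdsec}. Finally, it is natural to expect that on the scales $\ell_\mu$ and $t_\mu$ the walk converges to a process living on the dynamical scaling limit of \cite{GPS}, and that $r(\ell_\mu)D(\mu)$ converges. We do not prove either statement.

\section{Preliminaries}\label{prelimsec}

Distances and diameters are measured in the supremum norm $|\cdot|$. We write $\La_n(z):=z+\La_n$, and $\partial\La_n(z)$ for the set of sites at distance $n$ from $z$. Unless stated otherwise, the scales $\ell,m,n,s$ and the ratios $K,K'$ are powers of two. A configuration $\om$ is identified with its set of open sites, and $\om^x$ is obtained from it by changing the state of $x$. The law of percolation with parameter $p$ is $\bP_p$, and $\|\cdot\|_q$ is the $L^q$ norm. The constants $c,C\in(0,\infty)$ may change from line to line.

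For $f:\Z^2\to\mathbb R$, let $\cE_\om(f;\La)$ be the sum of $(f(x)-f(y))^2$ over the edges with both endpoints in $\om\cap\La$, and let $R_\La$ be the associated effective resistance. We omit $\La$ when it is $\Z^2$. On each cluster of $\om\cap\La$, the function $R_\La$ is a metric, it decreases when $\om$ or $\La$ is enlarged, and
\begin{equation}\label{rfluc}
|f(x)-f(y)|^2\leq R_\La(x,y)\,\cE_\om(f;\La).
\end{equation}

\subsection{Variational formula}

Let $g(y):=y_1$ be the first coordinate of $y$, and define shifts by $\sigma_y\om:=\om-y$. To a bounded function $F$ of finitely many sites (a \emph{local function}), we associate $h(\om,y):=g(y)+F(\sigma_y\om)$, and set
\[\cS_p(F):=\sum_{e\in B}\bE_p\left[\mathbf 1_{\{0,e\in\om\}}\left(h(\om,e)-h(\om,0)\right)^2\right],\qquad \cN(F):=\sum_{x\in\Z^2}\bE_{1/2}\left[(F(\om^x)-F(\om))^2\right].\]
We abbreviate $\cS:=\cS_{1/2}$, and define
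\[\Phi_\mu(\lambda):=\inf_{F\text{ local}}\left\{\cS(F)+\frac\mu4\cN(F)+\lambda\bE_{1/2}[F^2]\right\}.\]
The next lemma is a standard consequence of reversibility, cf.\ \cite{DFGW,KV}.

\begin{lemma}\label{var}
It holds that $\msd_\mu(t)\asymp t\Phi_\mu(1/t)$, and $\msd_\mu(t)/t$ converges as $t\to\infty$.
\end{lemma}
\begin{proof}
By rotational symmetry, $\msd_\mu(t)$ is a fixed multiple of $\bE[g(X_t)^2]$. The environment seen from the walk, $(\xi_t)_{t\geq0}$ say, is reversible with respect to $\bP_{1/2}$, and local functions form a core for its Dirichlet form. Let $\mathcal L$ be its generator, let $b(\om):=\sum_{e\in\pm B}\mathbf 1_{\{0,e\in\om\}}g(e)$ be the local drift, and let $\nu$ be the spectral measure of $b$ for $-\mathcal L$. Expanding the square in $\cS(F)$ gives
\[\Phi_\mu(\lambda)=\cS(0)-\langle b,(\lambda-\mathcal L)^{-1}b\rangle=\Phi_\mu(0+)+\int\frac{1}{1+u/\lambda}\,\frac{\nu(du)}u.\]
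The process $g(X_t)-\int_0^tb(\xi_u)du$ is a martingale with variance $2\cS(0)t$. Its two terms are orthogonal, since the first is odd and the second even under time reversal. Hence
\[\frac{\bE[g(X_t)^2]}{2t}=\Phi_\mu(0+)+\int\frac{1-e^{-ut}}{ut}\,\frac{\nu(du)}u.\]
Both claims follow, because $(1+w)^{-1}\leq(1-e^{-w})/w\leq2(1+w)^{-1}$ for $w>0$.
\end{proof}

\subsection{Arm events}\label{armsec}

Let $A_1(x,n)$ be the event that an open path joins $x$ to $\partial\La_n(x)$. Let $A_4(x,n)$ be the event that the neighbours of $x$ are joined to $\partial\La_n(x)$ by four paths avoiding $x$, which are alternately open and closed; this does not depend on the state of $x$. By duality, $A_4(x,n)$ occurs if two distinct clusters of $(\om\setminus\{x\})\cap\La_n(x)$ each contain a neighbour of $x$ and a site of $\partial\La_n(x)$. For integers $n\geq1$ we put $\pi_j(n):=\bP_{1/2}(A_j(0,n))$, and also $\pi_j(0):=1$.

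The \emph{window} at scale $\ell$ is $I_\ell:=[\frac12,\frac12+\theta(\ell)^{-1}]$, where we always take $\ell$ large enough that $\theta(\ell)\geq4$. In addition to the Russo-Seymour-Welsh (RSW) estimates, we use the following parts of Kesten's scaling theory \cite{Kes}; see \cite{Nol} for an account on the triangular lattice.
\begin{description}
\item[P1] We have $\pi_j(2n)\asymp\pi_j(n)$ for $j=1,4$. There is an $\alpha\in(0,1)$ such that both $v(m)/v(n)$ and $\theta(m)/\theta(n)$ are at most $C(m/n)^\alpha$ for $m\leq n$.
\item[P2] If $p\in I_\ell$ and $m<n\leq\ell$, then $\bP_p(A_j(0,n))\leq C\pi_j(n)$, and four alternating paths cross $\La_n\setminus\La_m$ with probability at most $C\pi_4(n)/\pi_4(m)$.
\item[P3] For each $\eta>0$, the maximal number of disjoint open paths in $\La_n$ of diameter at least $\eta n$ has an exponential tail, uniformly in $\ell$, $p\in I_\ell$ and $n\leq\ell$. (This is RSW combined with the BK inequality.)
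\item[P4] Given $\eta,\delta>0$, there is an $A<\infty$ such that, for large $\ell$ and $p=\frac12+A/\theta(\ell)$, the following has probability at least $1-\delta$: any two open paths in $\La_{2\ell}$ of diameter at least $\eta\ell$ are connected in $\La_{3\ell}$. (The correlation length is $o(\ell)$ as $A\to\infty$, so all the rectangles of a fine grid are likely to be crossed.)
\end{description}
We also need a stability estimate of Garban, Pete and Schramm \cite[Section 8]{GPS}.
\begin{description}
\item[P5] Fix $A>0$ and $\eta_0\in(0,1)$. Let $\om$ be critical, and let $S$ be an independent random set that contains each site independently with probability $2A/\theta(\ell)$. Let $\hat A_4(x,n)$ be the event that $A_4(x,n)$ holds for some configuration that agrees with $\om$ off $S$. Then
\[\lim_{\eta\to0}\limsup_{\ell\to\infty}\frac{\bP\big(\hat A_4(0,\eta_0\ell)\text{ holds, and }\om\notin A_4(0,\eta\ell)\big)}{\pi_4(\ell)}=0.\]
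\end{description}
Bounds of the following type are well known for one-arm events, see \cite{Kiss} for example.

\begin{lemma}\label{piv}
Let $q\in\mathbb N$, $p\in I_\ell$ and $s\leq\ell$. For sites $x_1,\dots,x_q$, put $d_1:=s$ and $d_i:=s\wedge\min_{j<i}|x_i-x_j|$. Then
\begin{equation}\label{multi}
\bP_p\Big(\bigcap_{i=1}^qA_4(x_i,s)\Big)\leq C_q\prod_{i=1}^q\pi_4(d_i).
\end{equation}
In particular, $V(z,s):=\#\{x\in\La_s(z):A_4(x,s/2)\text{ holds}\}$ satisfies $\|V(z,s)\|_q\leq C_q\theta(s)$ for $s\geq2$.
\end{lemma}
\begin{proof}
Among the integers $k\geq0$ with $2^{k+1}\leq s$, call $k$ regular if no distance $|x_i-x_j|$ lies in $[2^{k-2},2^{k+3}]$. At most $3q^2$ of them are not regular. For each maximal run $[a,b]$ of regular integers, the points split into groups of diameter less than $2^{a-2}$, at mutual distance more than $2^{b+3}$. About the point $x_i$ of lowest index in each group, take the annulus $\La_{2^{b+1}}(x_i)\setminus\La_{2^a}(x_i)$. These annuli, over all runs and groups, are disjoint, and each is crossed by four alternating paths. The annuli centred at $x_i$ cover every regular $k$ with $2^{k+1}\leq d_i$. By P1 and P2, their probabilities therefore multiply to at most $C_q\pi_4(d_i)$, which gives \eqref{multi}. Next, P1 implies $\sum_{x\in\La_s(z)}\pi_4(s\wedge|x-y|)\leq C\theta(s)$ for every $y$. Summing \eqref{multi} (at scale $s/2$) over $x_q,\dots,x_1$ in turn gives the moment bound.
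\end{proof}

\subsection{Resistance of critical clusters}

The following is \cite[Theorem 1.1 and Corollary 1.2]{DMMY}. For the range of $\beta$, which is due to Miller and Yuan, see \cite[Section 1.4]{DMMY}.

\begin{thm}[\cite{DMMY}]\label{dmmy}
It holds that $r(n)=n^{\beta+o(1)}$. There are constants $\tilde r(n)\asymp r(n)$ and $\tilde v(n)\asymp v(n)$ for which the following is true for each $j$. Under $\bP_{1/2}$, take the cluster (open or closed) in $\La_n$ with the $j$th largest diameter. Equip it with its resistance metric divided by $\tilde r(n)$, its counting measure divided by $\tilde v(n)$, and the map $x\mapsto x/n$. This object converges in law in the Gromov-Hausdorff-Prohorov-function topology. The limit is a ${\rm CLE}_6$ gasket, which is a compact metric space with a finite measure of full support and a continuous map into the plane.
\end{thm}

The convergence is used only through the next statement.

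\begin{lemma}\label{tight}
Given $\eta,\delta>0$, there is an $M$ such that the following has $\bP_{1/2}$-probability at least $1-\delta$ for every $n$. At most $M$ clusters of $\om\cap\La_n$ have diameter at least $\eta n$, and each such cluster $\mathcal C$ satisfies:\\
(a) $R_{\La_n}(x,y)\leq Mr(n)$ for all $x,y\in\mathcal C$;\\
(b) $R_{\La_n}(x,y)\geq r(n)/M$ for all $x,y\in\mathcal C$ with $|x-y|\geq\eta n$;\\
(c) $\mathcal C$ can be covered by $M$ resistance balls of radius $\eta r(n)$;\\
(d) $\#\{y\in\mathcal C:|y-x|\leq\eta n\}\geq v(n)/M$ for all $x\in\mathcal C$.
\end{lemma}
\begin{proof}
By P3 and symmetry, the number of open or closed clusters of diameter at least $\eta n$ is tight, so only boundedly many $j$ matter. For each, realise the convergence in Theorem \ref{dmmy} almost-surely. Then, for large $n$, (a) and (c) follow from compactness of the limit, and (b) from uniform continuity of its map into the plane. Part (d) follows from this continuity and the fact that the limiting measure of balls of a fixed radius is bounded below. Small $n$ are dealt with by increasing $M$.
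\end{proof}

We next introduce cut-off functions. Set
\[\kappa(z,n):=\min\left\{\cE_\om(\phi):\:0\leq\phi\leq1,\ \phi=1\text{ on }\La_n(z),\ \phi=0\text{ off }\La_{2n}(z)\right\}.\]
Let $\phi_{z,n}$ be a minimiser, chosen in a translation-covariant way as a function of $\om\cap\La_{2n+1}(z)$. For $n\geq4$, define $\kappa^*(n)\geq\kappa(0,n)$ in the same way, but requiring $\phi=1$ on $\La_{5n/4}$ and $\phi=0$ off $\La_{7n/4}$.

\begin{lemma}\label{critcut}
We have $r(2n)\asymp r(n)$, and the variables $r(n)\kappa^*(n)$ are tight under $\bP_{1/2}$.
\end{lemma}
\begin{proof}
Consider the clusters of $\om\cap\La_{2n}$ that meet both $\La_{5n/4}$ and the complement of $\La_{7n/4}$. For such a cluster, let $\mathcal C'$ and $\mathcal C''$ be its intersections with these two sets. By two applications of Lemma \ref{tight}, the following holds with probability as close to one as we wish, for suitable $M,M'$. There are at most $M$ such clusters; for each, $\mathcal C'$ and $\mathcal C''$ are at resistance distance at least $d:=r(2n)/M$; and each of these parts is covered by $M'$ resistance balls of radius $d/16$ centred in that part.

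For centres $a\in\mathcal C'$ and $b\in\mathcal C''$, choose $f_{ab}$ with $f_{ab}(a)=1$, $f_{ab}(b)=0$ and energy at most $1/d$. By \eqref{rfluc}, $f_{ab}\geq3/4$ on the ball about $a$, and $f_{ab}\leq1/4$ on the ball about $b$. Thus $\max_a\min_b\,0\vee(2f_{ab}-\frac12)\wedge1$ equals one on $\mathcal C'$, vanishes on $\mathcal C''$, and has energy at most $4M'^2/d$. On all other clusters, and at closed sites, we can use constant values. So $r(2n)\kappa^*(n)$ is tight.

For the first claim, let $n\geq8$. By RSW, with probability at least $c$ an open path in $\La_{2n}$ runs from some $x\in\La_{n/2}$ to some $y'\in\partial\La_{2n}$. Let $y$ be its first site in $\partial\La_n$. For a large constant $M$, with positive probability we then have both
\[\frac{r(2n)}M\leq R_{\La_{2n}}(x,y)\leq R_{\La_n}(x,y)\leq Mr(n),\qquad\frac{r(n)}M\leq\frac1{\kappa^*(n/2)}\leq R_{\La_{2n}}(x,y')\leq Mr(2n).\qedhere\]
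\end{proof}

Given $M\geq1$, call $z\in m\Z^2$ \emph{bad} if $\kappa(z,m)>M/r(m)$, and \emph{good} otherwise. The \emph{cell} of $z$ is $z+(-m/2,m/2]^2$. A \emph{chain} is a sequence of distinct points of $m\Z^2$, with consecutive points at distance $m$. The states of points that are congruent modulo $7m$ are independent. Hence, by counting chains, there is an absolute constant $\delta_0>0$ such that, for any $p$, if $\bP_p(0\text{ is bad})\leq\delta_0$, then
\begin{equation}\label{peierls}
\bP_p\left(\text{some chain of $k$ points from $0$ has at least $k/2$ bad points}\right)\leq2^{-k},\qquad\forall k\geq1.
\end{equation}

\begin{lemma}\label{kmom}
Suppose $\bP_p(\kappa(0,m)>M/r(m))\leq\delta_0$ for all $m\leq n$. Then $\|\kappa(0,n)\|_q\leq C_qM/r(n)$ for each $q$.
\end{lemma}
\begin{proof}
Let $m=n/K$ with $64\leq K\leq n$. Let $G$ consist of $m\Z^2\cap\La_n$ and all points that can be reached from there by steps of length $m$ onto bad points. By \eqref{peierls}, we have $G\subseteq\La_{5n/4}$ except with probability $CK^22^{-K/4}$. Let $G'$ be the set of points of $m\Z^2\setminus G$ at distance $m$ from $G$; these are good. Define $\phi$ to be one on the cells of $G$, and $\max_{z\in G'}\phi_{z,m}$ elsewhere. An edge leaving the cells of $G$ enters a cell of $G'$, where $\phi=1$. So, when $G\subseteq\La_{5n/4}$,
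\[\kappa(0,n)\leq\cE_\om(\phi)\leq\sum_{z\in G'}\kappa(z,m)\leq\frac{CK^2M}{r(m)}\leq\frac{CK^{C}M}{r(n)},\]
where the last step uses Lemma \ref{critcut}. For $K>n$, the resulting bound holds surely, since $\kappa(0,n)\leq Cn^2$ and $r(n)\leq Cn^C$. This tail estimate gives all moments.
\end{proof}

\begin{lemma}\label{growth}
After decreasing $\alpha$ if necessary, $r(m)\leq C(m/n)^\alpha r(n)$ for $m\leq n$.
\end{lemma}
\begin{proof}
By Lemma \ref{critcut}, it is enough to find $K$ such that $r(n/K)\leq r(n)/2$ for all $n\geq K$. The same lemma allows us to fix $M$ so that \eqref{peierls} holds at $p=1/2$ for every $m$. With probability at least $c$, there is an open left-right crossing of $\La_n$ whose cluster is covered by $M'$ resistance balls of radius $r(n)/5M$, where $M'$ is a constant given by Lemma \ref{tight}. Put $m=n/K$. The points whose cells meet the crossing include a chain of $K$ points. If $K$ is large, then \eqref{peierls} shows that, with positive probability, this chain moreover has $K/98>M'$ good points at mutual distance at least $7m$. Pick a site of the crossing in each of their cells. Applying \eqref{rfluc} to the functions $\phi_{z,m}$, we see that these sites are at mutual resistance at least $r(m)/M$. Two of them share a ball, and so $r(m)\leq2r(n)/5$.
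\end{proof}

\section{Resistance in the near-critical window}\label{ncsec}

The aim of this section is to show that cut-off functions have energy of the critical order throughout the window $I_\ell$ (Proposition \ref{nccut}). We fix $q:=\lceil12/\alpha\rceil$, and couple the configurations by setting $\om_p:=\{x:U_x\leq p\}$, where the $U_x$ are independent and uniform on $[0,1]$. None of the constants depend on $\ell$ or on $p\in I_\ell$.

\subsection{Added sites}

The \emph{scale} $s(x,\om)$ of a site is the smallest $s\geq16$ such that at most one cluster of $(\om\setminus\{x\})\cap\La_s(x)$ contains both a neighbour of $x$ and a site of $\partial\La_s(x)$. Thus $s(x,\om)>s\geq16$ implies $A_4(x,s)$. Given $p\in I_\ell$, we say $x$ is \emph{added} if $U_x\in(\frac12,p]$. In this case we put $s_x:=s(x,\om_{U_x})$, and call $\La_{s_x}(x)$ the \emph{patch} of $x$. Conditioning on $U_x$ and applying P1 and P2 gives
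\begin{equation}\label{added}
\bP(x\text{ is added and }s_x\geq s)\leq\frac{C\pi_4(s)}{\theta(\ell)}\leq Cs^{-2}\left(\frac s\ell\right)^\alpha,\qquad16\leq s\leq\ell.
\end{equation}
Let $Z_m$ be the union of the patches with $s_x\leq m$, and call its connected components \emph{islands}. A box is \emph{$m$-calm} if every added site in it has $s_x\leq m$, and every island that meets it has diameter at most $16m$. To show that this is typical, we use a recursion familiar from the Boolean model, cf.\ \cite{Gou}.

\begin{lemma}\label{calm}
For $16\leq m\leq\ell$ and any integer $n\geq m$, the box $\La_n$ fails to be $m$-calm with probability at most $C(n/m)^2(m/\ell)^\alpha$.
\end{lemma}
\begin{proof}
Let $H(z,m)$ be the event that a path in $Z_m$ joins $\La_{4m}(z)$ to the complement of $\La_{8m}(z)$, and let $b(m)$ be its probability. The event is determined by the $U_x$ with $x\in\La_{11m}(z)$, and $b(m)=0$ for $m<16$. Put $m':=m/32$. By \eqref{added}, except with probability $C(m/\ell)^\alpha$, no added site in $\La_{10m}$ has $s_x>m'$. In that case, a path realising $H(0,m)$, stopped on leaving $\La_{8m}$, lies in $Z_{m'}$. It visits $\partial\La_{5m}$ and $\partial\La_{7m}$, so $H(z,m')$ and $H(z',m')$ both occur for two points of $m'\Z^2\cap\La_{8m}$ at distance more than $22m'$. By independence,
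\[b(m)\leq C_1b(m/32)^2+C_1(m/\ell)^\alpha.\]
Induction gives $b(m)\leq2C_1(m/\ell)^\alpha$ as long as $4C_1^2(m/\ell)^\alpha\leq1$. Hence $b(m)\leq C(m/\ell)^\alpha$ for all $m$. The lemma follows from \eqref{added} and a union bound over $m\Z^2\cap\La_{n+m}$.
\end{proof}

\begin{lemma}\label{reroute}
Suppose $\La_{2n}$ is $m$-calm and $16m\leq n$. If two sites outside $Z_m$ are connected in $\om_p\cap\La_n$, then they are connected in $\om_{1/2}\cap\La_{2n}$.
\end{lemma}
\begin{proof}
Let $\Gamma\subseteq\La_{2n}$ be the union of a connecting path and the islands that it meets. Then $\Gamma$ contains the patch of each of its added sites. Close these sites one at a time, in decreasing order of $U_x$. Suppose that, when $x$ is to be closed, a self-avoiding open path in $\Gamma$ between our two sites passes through $x$. Its endpoints lie outside the patch of $x$, so both of its halves join a neighbour of $x$ to $\partial\La_{s_x}(x)$. By the definition of $s_x$, these two neighbours are connected inside the patch without using $x$. Thus the connection in $\Gamma$ survives every step.
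\end{proof}

\subsection{Moments of local resistances}

Let $Q(z,n)$ be the maximum of $R_{\La_{4n}(z)}(x,y)$ over pairs $x,y$ that are connected in $\om\cap\La_n(z)$, or zero if there are none. At criticality, superpolynomial tail bounds for resistances are established in \cite{DMMY}. We require moments throughout the window, and will derive these from tightness alone.

\begin{propn}\label{Qmom}
There is a $c_0>0$ such that $\|Q(0,n)\|_q\leq Cr(n)$ under $\bP_p$ for all $p\in I_\ell$ and $n\leq c_0\ell$.
\end{propn}
\begin{proof}
Let $N(z,n)$ be the maximal number of disjoint open paths in $\La_n(z)$ of diameter at least $n/8$. Put $W:=(1+N)(1+Q)$ and $w(n):=\|W(0,n)\|_q$.

We first bound $w(n)$ in terms of a quantile of $W(0,n)$. Let $m=n/K$ with $K\geq256$, and consider a self-avoiding open path in $\La_n$ from $x_0$ to $y$. Given $x_i$, let $z_i\in m\Z^2$ be the point whose cell contains it, and let $\mathcal C_i$ be the cluster of $x_i$ in $\om\cap\La_m(z_i)$. Stop if $y\in\mathcal C_i$. Otherwise, let $x_{i+1}$ be the site that follows the last visit of the path to $\mathcal C_i$. The pairs $(z_i,\mathcal C_i)$ are distinct, and each $\mathcal C_i$ but the last has diameter at least $m/2$. Hence the triangle inequality gives
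\[Q(0,n)\leq\sum_{z\in m\Z^2\cap\La_n}W(z,m)\leq CW_1+CK^2W_2.\]
Here $W_1$ is the largest term of the sum, and $W_2$ is the maximum of $W(z,m)\wedge W(z',m)$ over pairs with $|z-z'|>8m$. The two variables in such a pair are independent, and so
\[\|W_2\|_{2q}^{2q}\leq CK^4w(m)^{2q}.\]
Next, for each $z$, the variable $N(0,n)$ is at most the maximal number of disjoint open paths of diameter at least $n/32$ in $\La_n\setminus\La_{4m}(z)$. This number is independent of $W(z,m)$, and by P3 its moments are bounded independently of $K$. Summing $q$th powers over $z$ gives $\|(1+N(0,n))W_1\|_q\leq CK^{2/q}w(m)$. For any $b>0$, we use these bounds on the event $\{W(0,n)>b\}$, applying H\"older's inequality to the term involving $W_2$. This yields
\begin{equation}\label{rec}
w(n)\leq b+C_2K^{2/q}w(n/K)\left(1+K^2\bP_p(W(0,n)>b)^{1/4q}\right),
\end{equation}
with $C_2$ independent of $K$.

To estimate the quantile, let $m=n/K'$ with $K'\geq256$, and suppose that $\La_{2n}$ is $(m/32)$-calm. Evaluate $Q$, $N$ and $W$ in $\om_p$, and let $Q^*$ be the maximum of $Q(z,m)$ over $z\in(m/4)\Z^2\cap\La_{2n}$. The endpoints of any $\om_p$-open path in $\La_{2n}$ of diameter at most $m/2+1$ are at $R_{\La_{4n}}$-distance at most $Q^*$. Now take an $\om_p$-open path in $\La_n$. Either it lies in one island, and so has diameter at most $m/2$, or its initial and final segments lead, within diameter $m/2+1$, to sites $x',y'\notin Z_{m/32}$. By Lemma \ref{reroute}, $x'$ and $y'$ are joined by an $\om_{1/2}$-open path in $\La_{2n}$. Considering separately whether or not the latter has diameter at most $m/2$, we obtain
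\[Q(0,n)\leq3Q^*+Q^\circ,\]
where $Q^\circ$ is the largest resistance diameter of a cluster of $\om_{1/2}\cap\La_{4n}$ of diameter at least $m/2$.

Given $\delta>0$, each of the following events has probability at least $1-\delta$:
\begin{itemize}
\item $1+N(0,n)\leq M_1(\delta)$, by P3;
\item $Q^*\leq(CK'^2/\delta)^{1/q}w(n/K')$, by Markov's inequality;
\item $1+Q^\circ\leq M_2(\delta,K')r(n)$, by Lemmas \ref{tight}, \ref{critcut} and \ref{growth};
\item $\La_{2n}$ is $(m/32)$-calm, by Lemma \ref{calm}, provided $512K'\leq n\leq c_0(\delta,K')\ell$.
\end{itemize}
Thus $\bP_p(W(0,n)>b)\leq4\delta$ for $b:=M_1M_2r(n)+3M_1(CK'^2/\delta)^{1/q}w(n/K')$.

Since $2/q<\alpha$, Lemma \ref{growth} allows us to choose, in this order: $K$ such that $2C_2K^{2/q}r(n/K)\leq r(n)/4$; $\delta$ such that $K^2(4\delta)^{1/4q}\leq1$; and $K'$ such that $3M_1(CK'^2/\delta)^{1/q}r(n/K')\leq r(n)/4$. Then \eqref{rec} gives
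\[\frac{w(n)}{r(n)}\leq C+\frac14\,\frac{w(n/K)}{r(n/K)}+\frac14\,\frac{w(n/K')}{r(n/K')}\]
for $512(K\vee K')\leq n\leq c_0\ell$. For smaller $n$, the variable $W(0,n)$ is bounded, and the result follows by induction.
\end{proof}

\subsection{Cut-off functions}

The next lemma is deterministic. It shows that the cost of opening a site is controlled by the energy near that site, multiplied by the product of a resistance and a conductance at the same scale.

\begin{lemma}\label{open}
Let $x\notin\om$ have finite scale $s=s(x,\om)$. Let $z\in s\Z^2$ and $z'\in(s/8)\Z^2$ be the points whose cells contain $x$. Given $f$ of finite support, there is an $f'$ that agrees with $f$ off $\La_s(x)$, takes values on $\La_s(x)$ in the convex hull of $f(\La_s(x))$, and satisfies
\[\cE_{\om\cup\{x\}}(f')\leq\cE_\om(f)+\big(1+2Q(z,2s)\kappa(z',s/8)\big)\,\cE_\om(f;\La_{8s}(z)),\]
where $Q$ and $\kappa$ are evaluated in $\om$.
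\end{lemma}
\begin{proof}
Among the clusters of $\om\cap\La_s(x)$ that contain a neighbour of $x$, let $\mathcal C$ be the one that meets $\partial\La_s(x)$, or the empty set if there is none. Let $\mathcal C'$ be the union of $\{x\}$ and the others, which are entire clusters of $\om$. Let $a$ be the value of $f$ at some site of $\mathcal C$, or at $x$ if $\mathcal C$ is empty. The function $\phi:=\phi_{z',s/8}$ equals one on the neighbours of $x$, and vanishes on $\partial\La_s(x)$. Put $f':=a$ on $\mathcal C'$, $f':=(1-\phi)f+\phi a$ on $\mathcal C$, and $f':=f$ elsewhere.

The edges of $\om\cup\{x\}$ that meet $\mathcal C'$ now carry no energy. The only other edges affected are those within $\mathcal C$, and for these
\[f'(y)-f'(y')=(1-\phi(y))(f(y)-f(y'))+(\phi(y)-\phi(y'))(a-f(y')).\]
Since $\mathcal C\subseteq\La_{2s}(z)$, the bound \eqref{rfluc} gives $(a-f(y'))^2\leq Q(z,2s)\cE_\om(f;\La_{8s}(z))$. Squaring and summing completes the proof.
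\end{proof}

\begin{propn}\label{nccut}
There is a $c_0>0$ such that $\bE_p[\kappa(0,n)]\leq C/r(n)$ for all $p\in I_\ell$ and $n\leq c_0\ell$.
\end{propn}
\begin{proof}
By Lemma \ref{critcut}, we can fix $M\geq1$ so that $\bP_{1/2}(\kappa^*(n)>M/2r(n))\leq\delta_0/3$ for all $n\geq4$, and so that $\kappa(0,n)\leq M/r(n)$ surely for $n\leq2^{11}$. By Lemma \ref{kmom}, it is enough to prove that
\begin{equation}\label{ind}
\bP_p\left(\kappa(0,n)>M/r(n)\right)\leq\delta_0,\qquad\forall p\in I_\ell,
\end{equation}
for $n\leq c_0\ell$. We use induction, and so suppose that $n>2^{11}$ and that \eqref{ind} holds at all smaller scales. Put $m:=n/128$.

Let $f_{1/2}$ be a minimiser for $\kappa^*(n)$ in $\om_{1/2}$. As $u$ increases from $1/2$ to $p$, define $f_u$ as follows. Whenever a site of $\La_{3n}$ with scale at most $m$ is opened, replace the current function by the one constructed in Lemma \ref{open}. At all other times, make no change. For $x\in\La_{3n}\setminus\om_u$ with $s=s(x,\om_u)\leq m$, and $z,z'$ as in that lemma, set
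\[j_x(u):=\big(1+2Q(z,2s)\kappa(z',s/8)\big)\frac{\cE_{\om_u}(f_u;\La_{8s}(z))}{\cE_{\om_u}(f_u)},\]
with everything evaluated in $\om_u$ and $0/0:=0$. Set $j_x(u):=0$ in all other cases. Let $J$ be the sum of $j_x(U_x-)$ over the added sites.

Suppose $\La_{3n}$ is $m$-calm. Each modification then takes place inside an island of diameter at most $n/8$, and preserves any constant value that the function has on that island. It follows that, for all $u$, $f_u=1$ on $\La_n$ and $f_u=0$ off $\La_{15n/8}$. In particular, opening sites outside $\La_{3n}$ does not change the energy. Lemma \ref{open} therefore shows that, on this event,
\begin{equation}\label{expJ}
\kappa(0,n)\text{ in }\om_p\text{ is at most }e^J\text{ times }\kappa^*(n)\text{ in }\om_{1/2}.
\end{equation}

It remains to bound $J$. The processes $j_x$ are adapted to the filtration generated by $(\om_u)$, and each closed site opens at rate $(1-u)^{-1}\leq4$. Hence
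\[\bE[J]\leq4\int_{1/2}^p\bE\Big[\sum_xj_x(u)\Big]du.\]
For each $s$, let $V_s^*$, $Q_s^*$ and $\kappa_s^*$ be the maxima of $V(z,s)$, $Q(z,2s)$ and $\kappa(z',s/8)$ over $z\in s\Z^2\cap\La_{4n}$ and $z'\in(s/8)\Z^2\cap\La_{4n}$. A cell of $s\Z^2$ in this region contains at most $V_s^*$ sites of scale $s$ if $s\geq32$, and boundedly many if $s=16$. Since the boxes $\La_{8s}(z)$ have bounded overlap,
\[\sum_xj_x(u)\leq C\sum_{16\leq s\leq m}(1+V_s^*)(1+Q_s^*\kappa_s^*).\]
The right-hand side no longer involves $f_u$. Each maximum is over $O((n/s)^2)$ variables, whose $q$th moments are controlled by Lemma \ref{piv}, by Proposition \ref{Qmom}, and by Lemma \ref{kmom} with the inductive hypothesis, respectively. As $r(2s)\asymp r(s/8)$ and $6/q\leq\alpha/2$, H\"older's inequality and P1 give
\[\bE\Big[\sum_xj_x(u)\Big]\leq CM\sum_{s\leq m}(n/s)^{6/q}\theta(s)\leq CM\theta(n).\]
Thus $\bE[J]\leq CM\theta(n)/\theta(\ell)\leq CMc_0^\alpha$. For $c_0$ small enough, independently of $n$, we obtain $\bP(J>\log2)\leq\delta_0/3$. By Lemma \ref{calm}, we may also assume that $\La_{3n}$ is $m$-calm with probability at least $1-\delta_0/3$. Now \eqref{ind} follows from \eqref{expJ} and the choice of $M$.
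\end{proof}

\section{Mean squared displacement}\label{msdsec}

We now estimate the infimum in Lemma \ref{var}. Throughout this section, $r$, $v$ and $\theta$ without an argument are evaluated at $\ell$. It will be enough to prove Propositions \ref{upper}, \ref{lowerstatic} and \ref{lowerdyn} for $\ell$ larger than some constant, since the remaining cases then follow by adjusting $c$ and $C$.

\subsection{Upper bound}

Averaging over a random enlargement of the configuration makes any function insensitive to resampling, in the following sense.

\begin{lemma}\label{smooth}
Let $p=\frac12+\eps$ with $\eps\in(0,\frac14]$, and let $F^+$ be local. Then $F(\om_{1/2}):=\bE[F^+(\om_p)\,|\,\om_{1/2}]$ satisfies
\[\cS(F)\leq\cS_p(F^+),\qquad\bE_{1/2}[F^2]\leq\bE_p[(F^+)^2],\qquad\cN(F)\leq\eps^{-1}\bE_p[(F^+)^2].\]
\end{lemma}
\begin{proof}
The first two bounds follow from Jensen's inequality and the inclusion $\om_{1/2}\subseteq\om_p$. For the third, put $\chi^p_x:=(\mathbf 1_{\{x\in\om_p\}}-p)/\sqrt{p(1-p)}$, and expand $F^+(\om_p)=\sum_Ta_T\prod_{x\in T}\chi_x^p$. A direct calculation gives $\bE[\chi_x^p\,|\,\om_{1/2}]=\varrho\chi_x^{1/2}$, where $\varrho^2=(1-2\eps)/(1+2\eps)\leq e^{-2\eps}$. Hence
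\[\cN(F)=4\sum_T|T|\varrho^{2|T|}a_T^2\leq\eps^{-1}\sum_Ta_T^2.\qedhere\]
\end{proof}

\begin{propn}\label{upper}
For each $\ell$, there is a local $F$ with $\cS(F)\leq C/r$, $\bE_{1/2}[F^2]\leq Cv$ and $\cN(F)\leq C\theta v$.
\end{propn}
\begin{proof}
Put $p:=\frac12+\theta^{-1}$, and let $n$ be the largest power of two not exceeding $c_0\ell$, with $c_0\leq1$ as in Proposition \ref{nccut}. By Lemma \ref{smooth}, it suffices to construct $F^+$ with $\cS_p(F^+)\leq C/r(n)$ and $\bE_p[(F^+)^2]\leq Cv(n)$. Define
\[f(y):=\frac{\sum_{z\in n\Z^2}g(z)\phi_{z,n}(y)}{\sum_{z\in n\Z^2}\phi_{z,n}(y)}.\]
The denominator is at least one, and only points $z$ within distance $2n$ of $y$ contribute. Thus $|f-g|\leq2n$, and $(f(y)-f(y'))^2\leq Cn^2\sum_z(\phi_{z,n}(y)-\phi_{z,n}(y'))^2$ for neighbours $y,y'$. By Proposition \ref{nccut}, the expected energy of $f$ on the edges meeting a cell of $n\Z^2$ is at most $Cn^2/r(n)$.

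Next, on each cluster of diameter less than $n$, replace $f$ by the average of $g$ over that cluster, and put $f=g$ at closed sites. This does not increase the energy of any open edge. Now $|f(y)-g(y)|$ is at most twice the minimum of $n$ and the diameter of the cluster of $y$. So P1 and P2 give
\[\bE_p\left[(f(y)-g(y))^2\right]\leq C\sum_{s\leq n}s^2\pi_1(s)\leq Cv(n).\]
Finally, average the functions obtained in this way from the $n^2$ translates of the grid $n\Z^2$. The result has the form $g(y)+F^+(\sigma_y\om)$ with $F^+$ local, and Jensen's inequality gives both of the required bounds.
\end{proof}

\subsection{Lower bound}

In this subsection, $\om$ is critical, $F$ is an arbitrary local function, and $h=h(\om,\cdot)$ is the associated function. We write $[f]_{\mathcal C}$ for the average of $f$ over a finite set $\mathcal C$. By translation invariance,
\begin{equation}\label{stat}
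\bE[\cE_\om(h;\La)]\leq|\La|\,\cS(F),\qquad\sum_x\bE\left[(h(\om^x,y)-h(\om,y))^2\right]=\cN(F).
\end{equation}
Short times can be handled with a single cluster.

\begin{propn}\label{lowerstatic}
For each $\ell$ and each local $F$, we have $r\cS(F)+v^{-1}\bE[F^2]\geq c$.
\end{propn}
\begin{proof}
By RSW and Lemma \ref{tight}(a),(d), with probability at least $c$ there is a cluster of $\om\cap\La_\ell$ with resistance diameter at most $Mr$, whose intersections $\mathcal C^\pm$ with $\{\pm g\geq\ell/2\}$ each have at least $v/M$ sites. On this event, \eqref{rfluc} and Jensen's inequality give
\[\ell^2\leq([g]_{\mathcal C^+}-[g]_{\mathcal C^-})^2\leq3Mr\,\cE_\om(h;\La_\ell)+\frac{6M}v\sum_{y\in\La_\ell}F(\sigma_y\om)^2.\]
It remains to take expectations.
\end{proof}

For long times, we build a network of clusters. The constants $\eta_0\geq\eta\geq\eta'$ (negative powers of two), $A$ and $M$ will be chosen in Lemma \ref{goodedge}. Let $S$ be as in P5, so that $\om\cup S$ is percolation with parameter $\frac12+A/\theta$. For $z\in\ell\Z^2$, let $y_z$ be the lexicographically first site that lies on an $\om$-open path in $\La_\ell(z)$ of diameter at least $\eta_0\ell$, if there is one. Call $x\in\La_{3\ell}(z)$ \emph{important} if $A_4(x,\eta\ell)$ holds, and let $V_z(\om)$ be the number of important sites. Let $S_z$ be the set of sites of $S\setminus\om$ that are important in $\om$. We say that an edge $\{z,z'\}$ of the square lattice $\ell\Z^2$, with $z'=z+\ell e_i$, is \emph{usable} if:
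\begin{description}
\item[U1] $y_z$ and $y_{z'}$ exist, and are connected in $(\om\cup S_z)\cap\La_{4\ell}(z)$;
\item[U2] the sites of $S_z$ are at mutual distance more than $2\eta'\ell$;
\item[U3] $|S_z|\leq M$, and $V_z(\om^x)\leq M\theta$ for each $x\in S_z$;
\item[U4] every cluster of $\om\cap\La_{4\ell}(z)$ of diameter at least $\eta'\ell$ has resistance diameter at most $Mr$, and at least $v/M$ sites.
\end{description}
This event depends only on $\om$ and $S$ in $\La_{5\ell}(z)$, and does not involve $F$.

\begin{lemma}\label{goodedge}
Given $\delta>0$, the constants can be chosen so that, for large $\ell$, each edge is usable with probability at least $1-7\delta$.
\end{lemma}
\begin{proof}
Take $z=0$. By RSW in many disjoint small boxes, we can choose $\eta_0$ so that $y_0$ and $y_{z'}$ both exist with probability at least $1-\delta$. By P4, we can then choose $A$ so that, outside a further event of probability $\delta$, they are connected in $(\om\cup S)\cap\La_{3\ell}$.

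Suppose this holds, but U1 fails. Starting from $\om\cup S_0$, open the remaining sites of $S\cap\La_{3\ell}$ one at a time. At some step, a site $x$ joins the clusters of $y_0$ and $y_{z'}$ in $\La_{4\ell}$. Both clusters have diameter at least $\eta_0\ell$, so $\hat A_4(x,\eta_0\ell/2)$ holds, whereas $x$ is not important in $\om$. These two events do not depend on whether $x\in S$. The expected number of such sites is therefore at most
\[C\ell^2\,\frac{A}{\theta}\,\bP\big(\hat A_4(0,\eta_0\ell/2)\text{ holds, and }\om\notin A_4(0,\eta\ell)\big).\]
By P5, this is less than $\delta$ if $\eta$ is small and $\ell$ is large.

Constants may now depend on $A$ and $\eta$. By \eqref{multi}, the expected number of pairs violating U2 is at most $C\theta^{-2}\ell^2\pi_4(\eta\ell)\theta(\eta'\ell)\leq C(\eta')^\alpha$, which is less than $\delta$ for small $\eta'$. Lemma \ref{piv} also gives $\bE[V_0^2]\leq C\theta^2$, and so $\bE|S_0|\leq C$. The map $\om\mapsto\om^x$ preserves both $\bP_{1/2}$ and the importance of $x$. Hence, for any $G\geq0$,
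\begin{equation}\label{flip}
\bE\Big[\sum_{x\in S_0}G(\om^x)\Big]\leq\frac{2A}\theta\,\bE[V_0(\om)G(\om)].
\end{equation}
Taking $G=\mathbf 1_{\{V_0>M\theta\}}$ bounds the probability that the second part of U3 fails by $C/M$. Thus, for large $M$, each part of U3 fails with probability at most $\delta$. The same is true of U4, by Lemma \ref{tight}.
\end{proof}

\begin{propn}\label{lowerdyn}
For each $\ell$ and each local $F$, we have $r\cS(F)+(\theta v)^{-1}\cN(F)\geq c$.
\end{propn}
\begin{proof}
The usable edges have a finite range of dependence. By \cite{LSS}, we can fix $\delta$ in Lemma \ref{goodedge} so that they dominate Bernoulli bond percolation with parameter $3/4$. This fixes all the constants. Write $h^x:=h(\om^x,\cdot)$ and $\La:=\La_{4\ell}(z)$, and define
\[Y_z:=r\,\cE_\om(h;\La)+\sum_{x\in S_z}\Big(r\,\cE_{\om^x}(h^x;\La)\mathbf 1_{\{V_z(\om^x)\leq M\theta\}}+\frac1v\sum_{y\in\La}(h^x(y)-h(y))^2\Big).\]
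We apply \eqref{flip} to the first term in the sum over $x$, and the independence of $S$ and $\om$ to the second. Together with \eqref{stat}, this gives
\begin{equation}\label{EY}
\bE[Y_z]\leq C\ell^2\left(r\cS(F)+(\theta v)^{-1}\cN(F)\right).
\end{equation}

We claim that, if $\{z,z'\}$ is usable, then
\begin{equation}\label{link}
(h(y_z)-h(y_{z'}))^2\leq CY_z.
\end{equation}
Indeed, take a self-avoiding path as in U1, and let $x_1,\dots,x_k$ be its sites in $S_z$, so that $k\leq M$. Removing them leaves $\om$-open segments, which lie in clusters $\mathcal C_0\ni y_z,\mathcal C_1,\dots,\mathcal C_k\ni y_{z'}$ of $\om\cap\La$. By U2 and the choice of $y_z$ and $y_{z'}$, each of these clusters has diameter at least $\eta'\ell$, so U4 applies to it. In $\om^{x_i}\cap\La$, any two sites of $\mathcal C_{i-1}\cup\mathcal C_i$ are at resistance at most $2Mr+2$. Thus \eqref{rfluc} gives
\[\big([h^{x_i}]_{\mathcal C_{i-1}}-[h^{x_i}]_{\mathcal C_i}\big)^2\leq Cr\,\cE_{\om^{x_i}}(h^{x_i};\La).\]
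On the other hand, the volume bound gives, for $j\in\{i-1,i\}$,
\[\big([h^{x_i}]_{\mathcal C_j}-[h]_{\mathcal C_j}\big)^2\leq\frac Mv\sum_{y\in\La}(h^{x_i}(y)-h(y))^2.\]
Lastly, $(h(y_z)-[h]_{\mathcal C_0})^2\leq Mr\,\cE_\om(h;\La)$, and similarly for $y_{z'}$ and $\mathcal C_k$. By U3, each of these boundedly many terms is at most $CY_z$, and \eqref{link} follows.

Now let $L$ be a large integer. By \cite[Lemma 11.22]{Gri}, with probability at least $1/2$ there are $cL$ edge-disjoint left-right crossings of $[0,L\ell]^2$ by usable edges. Since $F$ is bounded, $h(y_z)$ changes by at least $L\ell/2$ along each crossing, once $L$ is large enough. Summing over the crossings, and applying \eqref{link} and the Cauchy-Schwarz inequality, we find that on this event
\[cL^2\ell\leq CL\Big(\sum_{z\in\ell\Z^2\cap[0,L\ell]^2}Y_z\Big)^{1/2}.\]
Hence $\bE[Y_0]\geq c\ell^2$, with $c$ independent of $F$. Comparing this with \eqref{EY} completes the proof.
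\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\ell=\ell(t,\mu)$. By P1 and Lemma \ref{critcut}, doubling the argument changes $\tau$ and $\theta$ by at most constant factors. The minimality of $\ell$ (or, if $\ell=1$, the bounds $t\geq1$ and $\mu\leq1$) thus gives
\[\frac1{rv}\leq\max\{t^{-1},\mu\theta\}\leq\frac C{rv}.\]
With the function of Proposition \ref{upper}, we obtain $\Phi_\mu(1/t)\leq C/r$. Conversely, $\Phi_\mu(1/t)\geq c/r$ follows from Proposition \ref{lowerstatic} when $t^{-1}\geq1/rv$, and from Proposition \ref{lowerdyn} when $\mu\theta\geq1/rv$. Lemma \ref{var} now yields the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $n_t$ be the smallest power of two with $\tau(n_t)\geq t$, so that $\ell(t,\mu)=n_t\wedge\ell_\mu$. The limit $D(\mu)$ exists by Lemma \ref{var}, and letting $t\to\infty$ in Theorem \ref{main} shows that $D(\mu)\asymp1/r(\ell_\mu)$. Since $\tau(n)\theta(n)=n^{\beta+127/48+o(1)}$, we have $\ell_\mu=\mu^{-48/(48\beta+127)+o(1)}$. This gives the exponents for $D(\mu)$ and $t_\mu$.

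If $t\geq t_\mu$, then $\tau(n_t)\geq\tau(\ell_\mu)$. By P1 and Lemma \ref{growth}, this forces $n_t\geq c\ell_\mu$, and so $r(\ell(t,\mu))\asymp r(\ell_\mu)$. If $1\leq t\leq t_\mu$, then $\ell(t,\mu)=n_t$ and $t\asymp\tau(n_t)$. Hence $\msd_\mu(t)\asymp v(n_t)=t^{91/(48\beta+91)+o(1)}$.
\end{proof}

\end{document}
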